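# A path rule for branching to reductive spherical subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Francone and Ressayre described the multiplicity spaces for branching to a spherical subgroup of minimal rank as solution spaces of linear equations. We remove the minimal rank hypothesis and determine the dimensions of these spaces by a cancellation-free rule. For every connected reductive spherical subgroup, every branching multiplicity is the cardinality of a set of dominant Littelmann paths. Whether a path is counted depends only on its endpoint and on the sequence of walls it touches. For every symmetric pair, the test is an explicit recursion in the root system. The main ingredient is a vanishing theorem, which yields a Cartan–Helgason theorem for Demazure modules.

## 1. Introduction

Let $G$ be a simply connected semisimple complex group with flag variety $\mathcal B$. Let $H\subset G$ be a connected reductive *spherical* subgroup, meaning that $H$ has a dense orbit in $\mathcal B$. Then $H$ has finitely many orbits in $\mathcal B$ [Br1, Vi]. Fix a maximal torus and a Borel subgroup $T_H\subset B_H$ of $H$. Write $V_\lambda$ and $E_\nu$ for the irreducible modules of $G$ and $H$ with highest weights $\lambda$ and $\nu$. As in [FR], put
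$$
\operatorname{Mult}(\nu,\lambda)=(E_\nu^*\otimes V_\lambda^*)^H=\operatorname{Hom}_H(V_\lambda,E_\nu^*).
$$

### 1.1. Previous results

The main theorem of Francone and Ressayre [FR] treats the spherical pairs of minimal rank. These are the diagonal embeddings and
$$
\mathrm{Sp}_{2n}\subset \mathrm{SL}_{2n},\qquad \mathrm{Spin}_{2n-1}\subset \mathrm{Spin}_{2n},\qquad G_2\subset \mathrm{Spin}_7,\qquad F_4\subset E_6 .
$$
It identifies $\operatorname{Mult}(\nu,\lambda)$ with an intersection of kernels in $E_\nu^*$, extending the tensor product theorem of [PRV]. Kostant [Ko] gave a description of the same kind for all symmetric pairs. These descriptions do not compute the dimension, and [FR] express the hope that theirs will lead to combinatorial rules.

Positive rules are known for particular families.

* Tensor products and Levi subgroups are covered by Littelmann's rules [L1, L2] and by the polytopes of Berenstein and Zelevinsky [BZ].
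* Rules for $\mathrm{Sp}_{2n}\subset\mathrm{SL}_{2n}$ were given by Sundaram [Su] and Schumann–Torres [ST], among others. Jang and Kwon [JK] treat $\mathrm O_n\subset \mathrm{GL}_n$. Stable formulas for all classical symmetric pairs are in [HTW].
* Fei [Fe] recently constructed theta bases and polyhedral rules for $F_4\subset E_6$, $\mathrm{Spin}_9\subset F_4$, $G_2\subset\mathrm{Spin}_8$, $G_2\subset \mathrm{Spin}_7$, $\mathrm{SL}_3\subset G_2$, and $\mathrm{Sp}_{2n}\subset\mathrm{SL}_{2n}$ with $n\le5$. For $\mathrm{Spin}_9\subset F_4$ there is an earlier rule of Gornitskii; see the introduction of [Fe].

### 1.2. The rule

Let $\mathfrak X(H)$ be the character group of $H$. A *lift* of a dominant weight $\nu$ of $H$ is a triple $(B,\mu,\chi)$ such that

* $B$ is a Borel subgroup of $G$ containing $B_H$;
* $\mu$ is a dominant character of $B$, and $\chi\in\mathfrak X(H)$;
* $\nu=\mu+\chi$ on $B_H$.

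There are finitely many choices of $B$, one for each closed $H$-orbit in $\mathcal B$.

Given $B$, choose a maximal torus $T$ with $T_H\subset T\subset B$. We write $\Phi$ for the roots, $\alpha_i$ for the simple roots, $\omega_i$ for the fundamental weights, $P\supset P^+$ for the weights and dominant weights, and $W$ for the Weyl group. The Demazure product $\star$ on $W$ is the associative product with $s_i\star w=\max(w,s_iw)$. The Demazure product of a word $(i_1,\dots,i_k)$ is $s_{i_1}\star\dots\star s_{i_k}$.

Let $\mathcal P(\lambda)$ be the set of Lakshmibai–Seshadri paths $\pi:[0,1]\to P_{\mathbb R}$ of shape $\lambda$. Call $\pi$ *$\mu$-dominant* if $\mu+\pi(t)$ stays in the closed dominant chamber. For such a path, the set of walls
$$
\{i:\langle\mu+\pi(t),\alpha_i^\vee\rangle=0\}
$$
takes successive values $J_1,\dots,J_r$ as $t$ runs from $0$ to $1$, endpoints included. Let $w_J$ be the longest element of $\langle s_i:i\in J\rangle$. Define
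$$
w(\pi)=w_{J_1}\star\dots\star w_{J_r},\qquad \delta(\pi)=\mu+\pi(1).
$$
Let $\mathbf i(\pi)$ be any word with Demazure product $w(\pi)$.

For $\delta\in P^+$, the Demazure module $V_w(\delta)$ is the $B$-submodule of $V_\delta$ generated by the weight space of weight $w\delta$. Put
$$
I_w(\delta,\chi)=\operatorname{Hom}_{B_H}(V_w(\delta)\otimes\mathbb C_\chi,\mathbb C),\qquad
\Sigma_w=\{(\delta,\chi)\in P^+\times\mathfrak X(H):I_w(\delta,\chi)\ne0\}.
$$

**Theorem 1.** *Let $H\subset G$ be any connected reductive spherical subgroup.*

**(a)** *Every dominant weight of $H$ has a lift.*

**(b)** *Each $I_w(\delta,\chi)$ has dimension at most one. Each $\Sigma_w$ is the intersection of a lattice and a rational polyhedral cone, given in Proposition 8.*

**(c)** *For every lift $(B,\mu,\chi)$ of $\nu$ and every $\lambda\in P^+$,*
$$
\dim\operatorname{Mult}(\nu,\lambda)=\#\{\pi\in\mathcal P(\lambda):\ \pi\text{ is }\mu\text{-dominant},\ (\delta(\pi),\chi)\in\Sigma_{w(\pi)}\}.
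$$
*Moreover, $\operatorname{Mult}(\nu,\lambda)$ has a complete flag whose successive quotients are the lines $I_{w(\pi)}(\delta(\pi),\chi)$ attached to these paths.*

The finitely many sets $\Sigma_w$ do not depend on $\lambda$ or $\nu$. In general we compute them by a recursion on stabilizers. For symmetric pairs and pairs of minimal rank we describe them in terms of roots alone.

Suppose $H=G^\theta$ for an involution $\theta$, and let $B$ be $\theta$-stable. A *state* is a pair $(\Lambda,\epsilon)$, where $\Lambda$ is a subgroup of $P$ and $\epsilon$ assigns a sign to each root orthogonal to $\Lambda$. Let $\theta_\Lambda$ be the involution of $P_{\mathbb R}$ equal to $-1$ on $\Lambda$ and to $+1$ on $\Lambda^\perp$.

The *initial state* has $\Lambda=\{\delta\in P:\delta|_{T_H}=0\}$, and $\epsilon(\beta)$ is the eigenvalue of $\theta$ on $\mathfrak g_\beta$. Reading a letter $i$ changes the state as follows, where $\alpha=\alpha_i$.

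| Case | New $\Lambda$ | New $\epsilon(\beta)$ |
|---|---|---|
| 1. $\theta_\Lambda\alpha>0$, $\theta_\Lambda\alpha\neq\alpha$ | $s_\alpha\Lambda$ | $\epsilon(s_\alpha\beta)$ |
| 2. $\theta_\Lambda\alpha<0$, $\theta_\Lambda\alpha\neq-\alpha$ | $\Lambda$ | $\epsilon(\beta)$ |
| 3. $\theta_\Lambda\alpha=\alpha$, $\epsilon(\alpha)=1$ | $\Lambda$ | $\epsilon(\beta)$ |
| 4. $\theta_\Lambda\alpha=\alpha$, $\epsilon(\alpha)=-1$ | $\Lambda+\mathbb Z\alpha$ | $-\epsilon(\beta)$ if $\alpha+\beta\in\Phi$, otherwise $\epsilon(\beta)$ |
| 5. $\theta_\Lambda\alpha=-\alpha$ | $\{\delta\in\Lambda:\langle\delta,\alpha^\vee\rangle\text{ even}\}$ | $\epsilon(\beta)$ |

Let $\Lambda_{\mathbf i}$ be the lattice obtained from the initial state by reading the word $\mathbf i$ from left to right.

**Theorem 2.** *Let $H=G^\theta$. Every dominant weight $\nu$ of $H$ has a lift $(B,\mu,0)$ with $B$ stable under $\theta$. For such $B$, for $\delta\in P^+$, and for any word $\mathbf i$ with Demazure product $w$,*
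$$
I_w(\delta,0)\neq0\iff\delta\in\Lambda_{\mathbf i}.
$$
*Consequently*
$$
\dim\operatorname{Mult}(\nu,\lambda)=\#\{\pi\in\mathcal P(\lambda):\ \pi\text{ is }\mu\text{-dominant},\ \mu+\pi(1)\in\Lambda_{\mathbf i(\pi)}\}.
$$

When $w$ is the longest element, the equivalence is a form of the Cartan–Helgason theorem.

**Theorem 3.** *Let $(G,H)$ be one of the minimal rank pairs listed in §1.1. Every $\nu$ has a lift $(B,\mu,0)$. The dimension of $\operatorname{Mult}(\nu,\lambda)$ is the number of $\mu$-dominant $\pi\in\mathcal P(\lambda)$ such that $u\delta(\pi)$ vanishes on $T_H$ for some $u\le w(\pi)$.*

For a diagonal embedding and $\mu=(\nu,0)$, this is Littelmann's tensor product rule. In §8 we also extend the linear equations of [FR] and [Ko] to every spherical subalgebra.

**Example.** Take $\mathrm{SO}_3\subset\mathrm{SL}_3$ and write $(a,b)=a\omega_1+b\omega_2$. The initial state has $\Lambda=\mathbb Z(1,-1)$ and $\epsilon(\alpha_1+\alpha_2)=-1$. Cases 1, 4 and 5 give, in turn,
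$$
\Lambda_{2}=0\oplus\mathbb Z,\qquad \Lambda_{21}=2\mathbb Z\oplus\mathbb Z,\qquad \Lambda_{212}=2\mathbb Z\oplus2\mathbb Z .
$$
The five-dimensional $H$-module has the lift $\mu=(2,0)$. For $\lambda=(2,2)$ there are six $\mu$-dominant paths.

| Vertices of $\mu+\pi$ | $\mathbf i(\pi)$ | Counted |
|---|---|---|
| $(2,0),(4,2)$ | $2$ | no |
| $(2,0),(1,2),(2,3)$ | $2$ | no |
| $(2,0),(1,\frac12),(2,0),(3,1)$ | $2$ | no |
| $(2,0),(0,4)$ | $21$ | yes |
| $(2,0),(0,1),(1,2)$ | $21$ | no |
| $(2,0),(0,1),(2,0)$ | $212$ | yes |

The multiplicity is two, in agreement with the decomposition $27=1+5+5+7+9$.

### 1.3. What is new

To my knowledge, no positive rule was known for all symmetric pairs or for all reductive spherical pairs, nor a uniform one for the pairs of [FR]. In particular, I know of no earlier positive rule valid for all highest weights for any of
$$
C_3A_1\subset F_4,\qquad C_4,\ A_5A_1\subset E_6,\qquad A_7,\ D_6A_1\subset E_7,\qquad D_8,\ E_7A_1\subset E_8 .
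$$
Theorem 2 covers all of these.

The proof starts from the expansion of $e^\mu\operatorname{ch}V_\lambda$ in Demazure characters due to Lakshmibai–Littelmann–Magyar [LLM] and Joseph [Jo]. The element $w(\pi)$ comes from [LLM]. Each term contributes an Euler characteristic to the multiplicity. The new steps are to prove that this contribution is always $0$ or $1$ (Theorem 7) and to decide which.

The proof of Theorem 7 uses Teleman's quantization theorem [Te]. The gallery varieties of §3 and the five types of simple root in the table are standard tools in the study of orbits on flag varieties [RS, Br3].

## 2. Paths and Demazure characters

Let $D_if=(f-e^{-\alpha_i}s_if)/(1-e^{-\alpha_i})$ be the Demazure operator on $\mathbb Z[P]$. A product $D_{i_1}\cdots D_{i_k}$ depends only on the Demazure product $w$ of the word, and we denote it by $D_w$. For $\delta\in P^+$ we have $D_we^\delta=\operatorname{ch}V_w(\delta)$.

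Paths are piecewise linear with rational vertices, start at $0$, and end in $P$. For a path $\xi$, put $h_i(t)=\langle\xi(t),\alpha_i^\vee\rangle$ and $m_i=\min h_i$. We use the following properties of Littelmann's root operators $e_i,f_i$ [L1, L2, Ka].

**(P1)** The operators $e_i$ and $f_i$ are mutually inverse partial maps, and they change the endpoint by $\alpha_i$ and $-\alpha_i$. The path $e_i\xi$ is defined exactly when $m_i\le-1$. It agrees with $\xi$ on every initial interval on which $h_i\ge m_i+1$. If $f_i\xi$ is defined, it agrees with $\xi$ up to the last time at which $h_i=m_i$.

**(P2)** Let $\eta$ be a dominant path with endpoint $\delta$. The set $\mathcal P(\eta)$ generated from $\eta$ by the root operators is a crystal isomorphic to $\mathcal P(\delta)$, with character $\operatorname{ch}V_\delta$. For all its elements the minima $m_i$ are integers, and $\eta$ is its only dominant element.

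**(P3)** Let $\pi_\mu(t)=t\mu$. The set of concatenations $\mathcal P(\mu)*\mathcal P(\lambda)$ is the disjoint union of the sets $\mathcal P(\pi_\mu*\pi)$, where $\pi\in \mathcal P(\lambda)$ is $\mu$-dominant.

**(P4)** The set $\mathcal P_w(\eta)$ of all paths $f_{i_1}^{n_1}\cdots f_{i_k}^{n_k}\eta$ with $n_j\ge0$ depends only on the Demazure product $w$ of $(i_1,\dots,i_k)$. It increases with $w$ in the Bruhat order, and its character is $D_we^\delta$.

The following is a case of [LLM, Proposition 12]. We include a proof because the exact value of $w(\pi)$ matters.

**Proposition 4.** *For $\mu,\lambda\in P^+$,*
$$
e^\mu\operatorname{ch}V_\lambda=\sum_{\pi\in\mathcal P(\lambda),\ \mu\text{-dominant}}D_{w(\pi)}e^{\delta(\pi)} .
$$

*Proof.* Parametrize concatenations by $[0,2]$, and let $\eta=\pi_\mu*\pi$ be dominant. By (P3) and (P4), it suffices to prove
$$
\{\xi\in\mathcal P(\eta):\xi=\eta\text{ on }[0,1]\}=\mathcal P_{w(\pi)}(\eta). \tag{1}
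$$
For $1\le t\le2$, let $J(t)$ be the set of walls containing $\eta(t)$. Let $w_t$ be the Demazure product of the $w_J$ over the successive values of $J(\cdot)$ on $[t,2]$. Then:

* $w_1=w(\pi)$;
* $w_{t'}\le w_t$ for $t'\ge t$;
* $s_i\star w_t=w_t$ for $i\in J(t)$.

Suppose $\xi=\eta$ on $[0,t]$ and $i\in J(t)$. Then $h_i\ge0$ on $[0,t]$ and $h_i(t)=0$, so $h_i$ attains its minimum at some time $\ge t$. By (P1), $f_i\xi=\eta$ on $[0,t]$ whenever $f_i\xi$ is defined. Applying this to the factors of $w(\pi)$ from right to left proves the inclusion $\supset$ in (1).

Conversely, let $\xi\in\mathcal P(\eta)$ be dominant on $[0,t]$, with $t\ge 1$. By (P1) no $e_i$ changes this initial segment, and a sequence of $e_i$ takes $\xi$ to $\eta$. Hence $\xi=\eta$ on $[0,t]$.

We show that $\xi\in\mathcal P_{w_t}(\eta)$ by induction on the height of $\eta(2)-\xi(2)$. We may assume that $\xi\ne\eta$. We may also assume that $t$ is maximal, since enlarging $t$ shrinks $\mathcal P_{w_t}(\eta)$. Then $t<2$, and some $h_i$ becomes negative immediately after $t$. So $i\in J(t)$, and $m_i\le-1$ by integrality. The path $e_i\xi$ is defined and is dominant on $[0,t]$. By induction it lies in $\mathcal P_{w_t}(\eta)$. Therefore $\xi\in\mathcal P_{s_i\star w_t}(\eta)=\mathcal P_{w_t}(\eta)$. The case $t=1$ gives the inclusion $\subset$ in (1). ∎

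## 3. Gallery varieties

Fix $B\supset B_H$ and identify $\mathcal B=G/B$. The $H$-orbit of the base point is $H/B_H$. For $\delta\in P$ and $\chi\in\mathfrak X(H)$, put
$$
\mathcal L_\delta=G\times^B\mathbb C_{-\delta},\qquad \mathcal L_{\delta,\chi}=\mathcal L_\delta\otimes\mathbb C_{-\chi}.
$$
These are $H$-linearized line bundles. Let $p_i$ be the $\mathbb P^1$-fibration of $\mathcal B$ attached to $\alpha_i$. For a word $\mathbf i=(i_1,\dots,i_k)$, define
$$
Z_{\mathbf i}=\{(x_0,\dots,x_k)\in\mathcal B^{k+1}:\ x_0\in H/B_H,\ \ p_{i_j}(x_{j-1})=p_{i_j}(x_j)\text{ for all }j\},
$$
and let $q:Z_{\mathbf i}\to\mathcal B$ be the last projection. The variety $Z_{\mathbf i}$ is a tower of $\mathbb P^1$-bundles over $H/B_H$. It is smooth, irreducible, projective and rational.

Let $w$ be the Demazure product of $\mathbf i$. The fibre of $Z_{\mathbf i}\to H/B_H$ over the base point is the Bott–Samelson variety of $\mathbf i$, and $q$ maps it onto the Schubert variety $\overline{BwB}/B$. For reduced $\mathbf i$ and dominant $\delta$, the space of sections of $q^*\mathcal L_\delta$ on this fibre is $V_w(\delta)^*$ [BK, §3.3]. In that case, therefore,
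$$
H^0(Z_{\mathbf i},q^*\mathcal L_{\delta,\chi})^H=I_w(\delta,\chi). \tag{2}
$$

Define a linear form $\phi_\chi$ on $\mathbb Z[P]$ by
$$
\phi_\chi(e^\delta)=\sum_j(-1)^j\dim H^j(H/B_H,\mathcal L_{\delta,\chi})^H .
$$

**Lemma 5.** *If $(B,\mu,\chi)$ lifts $\nu$, then*
$$
\dim\operatorname{Mult}(\nu,\lambda)=\phi_\chi(e^\mu\operatorname{ch}V_\lambda). \tag{3}
$$
*For every word $\mathbf i$ with Demazure product $w$ and every $\delta\in P$,*
$$
\phi_\chi(D_we^\delta)=\sum_j(-1)^j\dim H^j(Z_{\mathbf i},q^*\mathcal L_{\delta,\chi})^H. \tag{4}
$$

*Proof.* The bundle $\mathcal L_{\mu,\chi}\otimes V_\lambda^*$ is filtered by the $\mathcal L_{\mu+\gamma,\chi}$, where $\gamma$ runs over the weights of $V_\lambda$ with multiplicity. By the Borel–Weil–Bott theorem, its cohomology on $H/B_H$ is $E_\nu^*\otimes V_\lambda^*$, in degree zero. This proves (3).

The projection $Z_{(\mathbf i,i)}\to Z_{\mathbf i}$ is a base change of $p_i$. Under $e^\gamma\mapsto[\mathcal L_\gamma]$, the class of $p_i^*Rp_{i*}\mathcal L_\delta$ in $G$-equivariant K-theory is $D_ie^\delta$. So (4) follows by induction on the length of the word. ∎

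Next we study the general fibre of $q$. The irreducible variety $q(Z_{\mathbf i})$ has finitely many $H$-orbits, so it has a dense open orbit $O$. For $x\in O$, the variety $q^{-1}(O)=H\times^{H_x}q^{-1}(x)$ is smooth and irreducible. Hence $q^{-1}(x)$ is smooth and projective, and $H_x$ permutes its components transitively.

Choose a component $F$, and let $\Gamma$ be its stabilizer in $H_x$. Then
$$
H_x^\circ\subset\Gamma\subset H_x,\qquad q^{-1}(O)=H\times^\Gamma F. \tag{5}
$$
We call $(x,\Gamma)$ a *marking* of $\mathbf i$. All markings of $\mathbf i$ are $H$-conjugate. The empty word has the marking $(B/B,B_H)$.

**Lemma 6.** **(a)** *Let $(x,\Gamma)$ be a marking of $\mathbf i$. Let $\ell=p_i^{-1}(p_i(x))$, let $M$ be the stabilizer of $\ell$ in $H$, and let $x'$ lie in the dense $M$-orbit of $\ell$. Then $(x',\,M^\circ\Gamma\cap H_{x'})$ is a marking of $(\mathbf i,i)$.*

**(b)** *For every word, $F$ is unirational.*

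*Proof.* Let $q'$ be the last projection of $Z_{(\mathbf i,i)}$. Its image is $p_i^{-1}(p_i(q(Z_{\mathbf i})))$, in which $H\ell=H\times^M\ell$ is open and dense. So $Hx'$ is the dense orbit of the image. Forgetting the last coordinate identifies $q'^{-1}(x')$ with $q^{-1}(\ell)$, equivariantly for $H_{x'}\subset M$.

Now $q^{-1}(\ell)$ is the fibre of $p_i\circ q$ over a point of the dense orbit of its image. As above, it is smooth and $M$ permutes its components transitively. Since $\ell\cap O=Mx$, it contains the nonempty $M$-stable open subset
$$
q^{-1}(\ell\cap O)=M\times^\Gamma F,
$$
which is therefore dense. It follows that the closure $F'$ of $M^\circ F$ is a component of $q^{-1}(\ell)$, and that its stabilizer in $M$ is $M^\circ\Gamma$. This proves (a).

The variety $F'$ is dominated by $M^\circ\times F$, and connected linear algebraic groups are rational. For the empty word $F$ is a point, so (b) follows by induction. ∎

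## 4. The vanishing theorem

We use three known results.

**(Q)** Let a reductive group $H$ act on a smooth irreducible variety $X$ that is projective over an affine variety. Fix an ample linearized line bundle with $X^{ss}\neq\emptyset$. Then
$$
H^j(X,\mathcal O)^H\cong H^j(X^{ss}/\!/H,\mathcal O)\quad\text{for all }j.
$$
For projective $X$ this is [Te, Propositions 2.6(a), 2.11(a) and Theorem 3.2.a]. The proof shows that the local cohomology of $\mathcal O$ along each Kirwan–Ness stratum of positive codimension has no invariants. For varieties projective over an affine variety, see [HL, §2.1 and Theorem 3.29].

**(R)** The quotient $X^{ss}/\!/H$ has rational singularities [Bo].

**(U)** A smooth projective unirational variety has $H^j(\mathcal O)=0$ for $j>0$. Indeed, it has no nonzero holomorphic $j$-forms, and Hodge symmetry applies.

**Theorem 7.** *Let $\mathbf i$ be any word, $\delta\in P^+$ and $\chi\in\mathfrak X(H)$. Put $Z=Z_{\mathbf i}$ and $\mathcal L=q^*\mathcal L_{\delta,\chi}$. Then*
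$$
\dim H^0(Z,\mathcal L)^H\le1,\qquad H^j(Z,\mathcal L)^H=0\quad\text{for }j>0.
$$

*Proof.* Choose $x,\Gamma,F$ as in (5), and let $\mathcal L_x$ be the fibre of $\mathcal L_{\delta,\chi}$ at $x$. The restriction of $\mathcal L$ to the connected projective variety $F$ is $F\times\mathcal L_x$. So for every $n\geq 0$,
$$
H^0(q^{-1}(O),\mathcal L^n)^H=(\mathcal L_x^{\otimes n})^\Gamma. \tag{6}
$$
In particular $\dim H^0(Z,\mathcal L^n)^H\le1$.

*Step 1: passing to a quotient.* Choose a very ample $H$-linearized line bundle $A$ on $Z$. Let $\mathbb P$ be the projective space of lines in $H^0(Z,A)$, and put
$$
X=\operatorname{Tot}(\mathcal L^{-1})\times\mathbb P .
$$
This is a smooth rational variety, and
$$
H^j(X,\mathcal O)=\bigoplus_{n\ge0}H^j(Z,\mathcal L^n). \tag{7}
$$
It suffices to show that $H^j(X,\mathcal O)^H=0$ for $j>0$.

Since $\delta$ is dominant, $\mathcal L^{-1}$ is a subbundle of the trivial bundle with fibre $V=V_\delta\otimes\mathbb C_\chi$. Thus $X$ is closed in $Z\times\mathbb P\times V$, and is projective over $V$. The pullback of $A\boxtimes\mathcal O(1)$ to $X$ is ample. It has a nonzero invariant section, given by the identity in $H^0(Z,A)\otimes H^0(Z,A)^*$. Hence $X^{ss}\ne\emptyset$.

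Let $Q$ be a projective resolution of singularities of $X^{ss}/\!/H$. By (Q) and (R),
$$
H^j(Q,\mathcal O)\cong H^j(X,\mathcal O)^H\quad\text{for all }j. \tag{8}
$$
The variety $Q$ is unirational, because $X$ is rational. It is projective over $\operatorname{Spec}R$, where $R=\mathcal O(X)^H$.

The ring $R$ is a finitely generated normal graded domain. By (6) and (7), its graded pieces have dimension at most one. So either $R=\mathbb C$, or $R=\mathbb C[f]$ with $f$ homogeneous of some degree $d>0$. In the first case $Q$ is projective, and (U) finishes the proof. Assume from now on that $R=\mathbb C[f]$.

*Step 2: the general fibre.* The function $f$ defines a projective morphism $g:Q\to\mathbb A^1$. By (8) with $j=0$, we have $g_*\mathcal O=\mathcal O$. So the general fibre $Q_a$ is smooth, projective and connected. We show that it is unirational.

The open subset of $X$ lying over $O$ is
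$$
X^\circ=H\times^\Gamma(F\times\mathcal L_x^{-1}\times\mathbb P).
$$
On $F\times\mathcal L_x^{-1}\times\mathbb P$ the function $f$ equals $ct^d$, where $t$ is a linear coordinate on $\mathcal L_x^{-1}$ and $c$ is a nonzero constant. Therefore $X^\circ\cap f^{-1}(a)$ is a finite union of images of $H\times F\times\mathbb P$. Its irreducible components are unirational by Lemma 6(b).

The rational map $X^\circ\dashrightarrow Q$ is dominant and commutes with the maps to $\mathbb A^1$. For general $a$, one of these components therefore dominates $Q_a$, so $Q_a$ is unirational. By (U) and generic base change, $R^jg_*\mathcal O$ has finite support for $j>0$.

*Step 3: the remaining fibres.* Extend $g$ to a morphism $\bar g:\bar Q\to\mathbb P^1$, with $\bar Q$ smooth and projective and $\bar g^{-1}(\mathbb A^1)=Q$. Since the base is a curve, the Leray spectral sequence gives a surjection
$$
H^j(\bar Q,\mathcal O)\longrightarrow H^0(\mathbb P^1,R^j\bar g_*\mathcal O).
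$$
For $j>0$ the left side vanishes by (U). A sheaf with finite support and no sections is zero, so $R^j\bar g_*\mathcal O=0$. Hence
$$
H^j(Q,\mathcal O)=H^0(\mathbb A^1,R^jg_*\mathcal O)=0 .
$$
The theorem follows from (7) and (8). ∎

Combining Theorem 7 with (4), and with (2) for a reduced word, gives
$$
\phi_\chi(D_we^\delta)=\dim H^0(Z_{\mathbf i},q^*\mathcal L_{\delta,\chi})^H=\dim I_w(\delta,\chi)\in\{0,1\} \tag{9}
$$
for every $\delta\in P^+$ and every word $\mathbf i$ with Demazure product $w$.

We now determine when the value is $1$. Let $\Delta_1,\dots,\Delta_m$ be the $H$-stable prime divisors of $\mathcal B$. Each $\Delta_j$ is the divisor of an invariant section of some $\mathcal L_{\delta_j,\chi_j}$ with $\delta_j\in P^+$. Since $H$ is connected, every nonzero invariant section of any $\mathcal L_{\delta,\chi}$ on $\mathcal B$ is a scalar multiple of a monomial in these sections.

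Take a marking $(x,\Gamma)$ of $\mathbf i$, which Lemma 6(a) computes letter by letter, and put
$$
\widetilde\Lambda_{\mathbf i}=\{(\delta,\chi)\in P\times\mathfrak X(H):\Gamma\text{ acts trivially on }\mathcal L_{\delta,\chi}|_x\},\qquad
C_{\mathbf i}=\sum_{j:\ x\notin\Delta_j}\mathbb Q_{\ge0}(\delta_j,\chi_j).
$$
A pair $(\delta,\chi)$ lies in $C_{\mathbf i}$ exactly when some positive power of $\mathcal L_{\delta,\chi}$ has an invariant section on $\mathcal B$ that does not vanish at $x$.

**Proposition 8.** *If $\mathbf i$ has Demazure product $w$, then $\Sigma_w=\widetilde\Lambda_{\mathbf i}\cap C_{\mathbf i}$.*

*Proof.* Keep the notation of the preceding proof. Let $(\delta,\chi)\in\widetilde\Lambda_{\mathbf i}\cap C_{\mathbf i}$. Then $\delta$ is dominant. By (6), $\mathcal L$ has a nonzero invariant section $\sigma$ on $q^{-1}(O)$. Some power $\mathcal L_{\delta,\chi}^n$ with $n>0$ has an invariant section $\tau$ on $\mathcal B$ with $\tau(x)\neq0$. By (6) again, $\sigma^n$ is a scalar multiple of $q^*\tau$. So $\sigma$ has no poles and extends to the smooth variety $Z$. By (9), $(\delta,\chi)\in\Sigma_w$.

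Conversely, let $(\delta,\chi)\in\Sigma_w$. It lies in $\widetilde\Lambda_{\mathbf i}$ by (9) and (6). Also $R\ne\mathbb C$, so $R$ is infinite-dimensional. Since $X\to V$ is projective, $\mathcal O(X)$ is finite over $\mathbb C[V]$. As $H$ is reductive, $R$ is finite over $\mathbb C[V]^H$. So some homogeneous invariant polynomial on $V$, of degree $n>0$, is not identically zero on $X$. It defines an invariant section of $\mathcal L^n_{\delta,\chi}$ on $\mathcal B$ that is not identically zero on $\overline O$, and hence is nonzero at $x$. Thus $(\delta,\chi)\in C_{\mathbf i}$. ∎

## 5. Proof of Theorem 1

Part (b) follows from (9) and Proposition 8.

### Part (c)

By (3), Proposition 4 and (9),
$$
\dim\operatorname{Mult}(\nu,\lambda)=\sum_\pi\phi_\chi\bigl(D_{w(\pi)}e^{\delta(\pi)}\bigr)=\sum_\pi\dim I_{w(\pi)}(\delta(\pi),\chi), \tag{10}
$$
where $\pi$ runs over the $\mu$-dominant paths in $\mathcal P(\lambda)$. This is the counting formula.

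By Mathieu's theorem [Ma], the $B$-module $\mathbb C_\mu\otimes V_\lambda$ has a filtration whose quotients are Demazure modules. The characters of distinct Demazure modules are linearly independent. So by Proposition 4 these quotients are the modules $V_{w(\pi)}(\delta(\pi))$.

Apply the left exact functor $\operatorname{Hom}_{B_H}(-\otimes\mathbb C_\chi,\mathbb C)$. By Frobenius reciprocity it sends $\mathbb C_\mu\otimes V_\lambda$ to $\operatorname{Mult}(\nu,\lambda)$. We obtain a filtration of this space whose quotients embed in the spaces $I_{w(\pi)}(\delta(\pi),\chi)$. By (10), all these embeddings are isomorphisms.

### Part (a)

Call an inclusion of connected reductive groups *good* if every dominant weight of the subgroup has a lift with $\chi=0$. Composites and direct products of good inclusions are good. The following inclusions are good.

**(i) $H=G^\theta\subset G$, with $G$ simply connected.** The centralizer $T$ of $T_H$ is a $\theta$-stable maximal torus, so no root vanishes on $T_H$. Restriction identifies the $\theta$-fixed part of $P_{\mathbb R}$ with the real span of the characters of $T_H$. Regard $\nu$ as a $\theta$-fixed vector.

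Choose a $\theta$-fixed vector close to $\nu$ that is regular for $G$ and strictly dominant for $H$. It defines a $\theta$-stable Borel subgroup $B\supset B_H$ whose closed chamber contains $\nu$.

The involution permutes the simple coroots, which form a basis of the cocharacter lattice of $T$. Their orbit sums $\gamma_j$ therefore form a basis of the cocharacter lattice of $T_H$. The numbers $n_j=\langle\nu,\gamma_j\rangle$ are nonnegative integers. Choose one index $i_j$ in each orbit. Then $\mu=\sum_j n_j\omega_{i_j}$ restricts to $\nu$.

**(ii) A subgroup of full rank.** Choose a regular vector close to $\nu$ and strictly dominant for the subgroup. Take the Borel subgroup it defines, and $\mu=\nu$.

**(iii) The derived subgroup of a reductive group.** Any extension of $\nu$ to a maximal torus is dominant.

**(iv) A diagonal $K\subset K^n$.** Take $\mu=(\nu,0,\dots,0)$.

**(v) $G_2\subset\mathrm{Spin}_7$.** The fundamental weights $\omega_1,\omega_2$ of $\mathrm{Spin}_7$ restrict to those of $G_2$.

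Items (i) and (v) give the lifts asserted in Theorems 2 and 3.

For the general case we use the classification of connected reductive spherical subgroups by Krämer, Brion and Mikityuk [Kr, Br2, Mi]. Let $H'$ be the derived group of $H$, and decompose $(G,H')$ as a direct product of indecomposable pairs. In each factor, the subgroup is the derived group of a spherical subgroup, namely the projection of $H$. By the classification, each factor is of one of the following kinds.

1. The subgroup is the derived group of a symmetric subgroup, or of a reductive subgroup of full rank (possibly the whole group).
2. The inclusion is $G_2\subset\mathrm{Spin}_7$, or the composite of one of the chains
$$
\mathrm{Sp}_{2n}\subset\mathrm{SL}_{2n}\subset\mathrm{SL}_{2n+1},\qquad G_2\subset\mathrm{Spin}_7\subset\mathrm{Spin}_8,
$$
$$
\mathrm{Spin}_7\subset\mathrm{Spin}_8\subset\mathrm{Spin}_9,\qquad \mathrm{Spin}_7\subset\mathrm{Spin}_8\subset\mathrm{Spin}_9\subset\mathrm{Spin}_{10}.
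$$
In the last two chains, $\mathrm{Spin}_7\subset\mathrm{Spin}_8$ is a triality twist of the standard inclusion, and so is symmetric.
3. The ambient group is a product of simple groups $G^{(j)}$. The subgroup is obtained from a product $\prod_j K^{(j)}$ by replacing some collections of isomorphic factors by their diagonals. Each $K^{(j)}\subset G^{(j)}$ is an equality or one of
$$
\mathrm{SL}_a\times\mathrm{SL}_b\subset\mathrm{SL}_{a+b},\qquad \mathrm{Sp}_{2a}\times\mathrm{Sp}_{2b}\subset\mathrm{Sp}_{2a+2b},\qquad \mathrm{Spin}_n\subset\mathrm{Spin}_{n+1}.
$$

Each of these is built from (i)–(v) by products and composites. So $H'\subset G$ is good.

Now let $\nu$ be a dominant weight of $H$. Lift its restriction to $H'$ to a triple $(B,\mu,0)$. The fixed locus of $B_H\cap H'$ in $\mathcal B$ is projective, and the connected centre of $H$ preserves each of its connected components. On each component, the character of $B_H\cap H'$ on the fibres of $\mathcal L_\mu$ is constant. By Borel's fixed point theorem we may therefore move $B$ within its component so that $B\supset B_H$, keeping a lift for $H'$.

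The character $\nu-\mu|_{T_H}$ is then trivial on $T_H\cap H'$, so it extends to a character $\chi$ of $H$. The triple $(B,\mu,\chi)$ is a lift of $\nu$. ∎

## 6. Proof of Theorem 2

Let $H=G^\theta$. This group is connected because $G$ is simply connected. The required lifts were constructed in §5(i). By Theorem 1(c) and Proposition 8, it remains to prove two claims for every word $\mathbf i$.

**(A)** For $\delta\in P$, we have $(\delta,0)\in\widetilde\Lambda_{\mathbf i}$ if and only if $\delta\in\Lambda_{\mathbf i}$.

**(B)** If $\delta\in\Lambda_{\mathbf i}$ is dominant, then $(\delta,0)\in C_{\mathbf i}$.

### The state of a marking

Let $(x,\Gamma)$ be a marking. The Borel subgroup $G_x$ contains a $\theta$-stable maximal torus $T_x$ (see [RS]). Conjugating $(T_x,G_x)$ to $(T,B)$, we identify the characters and roots of $T_x$ with $P$ and $\Phi$. In the rest of this section, $\theta$ acts on $P$ through this identification.

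Let $\Pi$ be a parabolic subgroup containing $T_x$, with Levi subgroup $L\supset T_x$. The group $\Pi\cap\theta\Pi$ has a Levi decomposition $(L\cap\theta L)\ltimes N$ in which both factors are $\theta$-stable. Hence
$$
H\cap\Pi=(L\cap\theta L)^\theta\ltimes N^\theta, \tag{11}
$$
and the unipotent group $N^\theta$ is connected.

Taking $\Pi=G_x$ shows that $\Gamma$ is the semidirect product of $S=\Gamma\cap T_x$ with a connected unipotent group, and that
$$
(T_x^\theta)^\circ\subset S\subset T_x^\theta .
$$
Let $\Lambda\subset P$ be the group of characters trivial on $S$. Then $(\delta,0)\in\widetilde\Lambda_{\mathbf i}$ exactly when $\delta\in\Lambda$. Moreover, $\Lambda$ spans the $(-1)$-eigenspace of $\theta$, so $\theta=\theta_\Lambda$ on $P_{\mathbb R}$.

For a $\theta$-fixed root $\beta$ of $T_x$, let $\epsilon(\beta)$ be the eigenvalue of $\theta$ on its root space. This attaches a state $(\Lambda,\epsilon)$ to $(x,\Gamma,T_x)$. For the empty word, $(B/B,B_H,T)$ gives the initial state.

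### Proof of (A)

We show that appending a letter $i$ changes this state according to the table. Use the notation $\ell,M,x'$ of Lemma 6, and put $\alpha=\alpha_i$.

Let $\Pi$ be the stabilizer of $\ell$ in $G$, so that $M=H\cap\Pi$. Its Levi subgroup $L$ has roots $\pm\alpha$ and derived group $G_\alpha\cong\mathrm{SL}_2$. In each case we choose $x'$ and a $\theta$-stable maximal torus $T'\subset L\cap\theta L$ fixing $x'$. Since $M^\circ\Gamma=M^\circ S$, Lemma 6 and (11) show that the new group $S$ is
$$
S'=T'\cap\bigl((L\cap\theta L)^{\theta}\bigr)^\circ S. \tag{12}
$$
We write $y_\beta$ for a root vector of weight $\beta$.

*Cases 1 and 2: $\theta\alpha\ne\pm\alpha$.* Here $L\cap\theta L=T_x$. We take $T'=T_x$, and (12) gives $S'=S$.

In Case 1, $\theta y_\alpha$ lies in the nilradical of $\operatorname{Lie}\Pi$. So $y_\alpha+\theta y_\alpha\in\operatorname{Lie}M$ acts on $\ell$ as $y_\alpha$ does, and its one-parameter group is transitive on $\ell\setminus\{x\}$. We take $x'=s_\alpha x$. The identification of the characters of $T_x$ with $P$ changes by $s_\alpha$, which gives row 1.

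In Case 2, the same argument applies to $y_{-\alpha}+\theta y_{-\alpha}$ and shows that the $M$-orbit of $x$ is dense. We take $x'=x$, and the state is unchanged.

In the remaining cases $L=\theta L$. The group $(L^\theta)^\circ$ is the product of the connected group $G_\alpha^\theta$ and a central subtorus of $L$ contained in $(T_x^\theta)^\circ\subset S$. So (12) becomes
$$
S'=T'\cap G_\alpha^\theta S .
$$

*Case 3.* Here $G_\alpha^\theta=G_\alpha$ is transitive on $\ell$. Take $x'=x$ and $T'=T_x$. Then $S'=\alpha^\vee(\mathbb C^*)S=S$, and the state is unchanged.

*Case 4.* Here $\theta$ acts on $G_\alpha=\mathrm{SL}_2$ as conjugation by $\operatorname{diag}(1,-1)$. So $G_\alpha^\theta=\alpha^\vee(\mathbb C^*)$. This group is contained in $S$ and is transitive on $\ell\setminus\{x,s_\alpha x\}$. Use the Cayley transform
$$
c=\frac1{\sqrt2}\begin{pmatrix}1&1\\-1&1\end{pmatrix}\in G_\alpha .
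$$
The element $n=c^{-1}\theta(c)=c^{-2}$ represents $s_\alpha$. Hence $T'=cT_xc^{-1}$ is $\theta$-stable, and we take $x'=cx$. Then $S'=S\cap T'=S\cap\ker\alpha$. Since $c$ centralizes $\ker\alpha$, the new lattice is $\Lambda+\mathbb Z\alpha$.

Transported back by $c$, the involution becomes $\operatorname{Ad}(n)\circ\theta$. Let $\beta$ be a root orthogonal to $\Lambda+\mathbb Z\alpha$. Its root space is the zero weight space of the irreducible $G_\alpha$-module given by the $\alpha$-string through $\beta$. This module has dimension $3$ if $\alpha+\beta\in\Phi$, and dimension $1$ otherwise. Accordingly $n$ acts on the root space by $-1$ or by $1$. This gives row 4.

*Case 5.* The Lie algebra of $G_\alpha^\theta$ is spanned by $y_\alpha+\theta y_\alpha$, where $\theta y_\alpha$ has weight $-\alpha$. So $G_\alpha^\theta$ moves $x$, and we take $x'=x$ and $T'=T_x$. Since $\theta$ inverts $\alpha^\vee(\mathbb C^*)=G_\alpha\cap T_x$, we have $G_\alpha^\theta\cap T_x=\{\alpha^\vee(\pm1)\}$. Thus $S'$ is generated by $S$ and $\alpha^\vee(-1)$. This gives row 5.

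Claim (A) follows by induction on the length of the word.

### Proof of (B)

Let $\delta\in\Lambda_{\mathbf i}$ be dominant, and take weights with respect to the torus $T_x$ produced by the induction. Then $\theta\delta=-\delta$. The twist of $V_\delta$ by $\theta$ is irreducible and has $-\delta$ as an extremal weight, so it is isomorphic to $V_\delta^*$. Hence $V_\delta$ carries a nondegenerate bilinear form $b$ with
$$
b(gu,\theta(g)u')=b(u,u')\qquad(g\in G).
$$
Let $v$ span the $G_x$-stable line, which has weight $\delta$. It pairs nontrivially only with the weight space of weight $-\theta\delta=\delta$, which is $\mathbb Cv$. Therefore $b(v,v)\ne0$.

The quadratic form $u\mapsto b(u,u)$ is $H$-invariant. It defines an invariant section of $\mathcal L_\delta^2$ that does not vanish at $x$. So $(\delta,0)\in C_{\mathbf i}$. ∎

## 7. Proof of Theorem 3

The lifts exist by §5(i) and §5(v). For a pair of minimal rank, every stabilizer $H_x$ with $x\in\mathcal B$ is connected and contains a maximal torus of $H$. Also, the $T_H$-fixed points of $\mathcal B$ are the points $uB/B$ with $u\in W$. Both facts are in [FR, §§2.2–2.3].

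By Theorem 1(c), it suffices to prove that for $\delta\in P^+$,
$$
(\delta,0)\in\Sigma_w\iff (u\delta)|_{T_H}=0\ \text{ for some }u\le w .
$$
Let $\mathbf i$ be a reduced word for $w$, with marking $(x,\Gamma)$. We may assume that $T_H$ fixes $x$. Since $H_x$ is connected, $\Gamma=H_x$.

Suppose $(\delta,0)\in\Sigma_w$. The projective variety $q^{-1}(x)$ has a $T_H$-fixed point $(x_0,\dots,x_k)$. Translating this point and the marking by an element of $N_H(T_H)$, we may assume $x_0=B/B$. Then $x=x_k$ lies in $\overline{BwB}/B$, so $x=uB/B$ with $u\le w$. By Proposition 8, $T_H$ acts trivially on $\mathcal L_\delta|_x$. This says that $(u\delta)|_{T_H}=0$.

Conversely, suppose $u\le w$ and $(u\delta)|_{T_H}=0$. A nonzero vector $v\in V_\delta$ of weight $u\delta$ is fixed by $T_H$. Its $B_H$-orbit is an orbit of a unipotent group, and so is closed. Since $H/B_H$ is complete, $Hv$ is closed too. Hence some homogeneous invariant polynomial of degree $n>0$ is nonzero at $v$.

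This polynomial gives an invariant section of $\mathcal L_\delta^n$ that is nonzero at the point $uB/B\in q(Z_{\mathbf i})$. The section is therefore nonzero on the dense orbit, so $(\delta,0)\in C_{\mathbf i}$. It also follows that $H_x$ acts trivially on $\mathcal L_\delta^n|_x$. Being connected, $H_x$ acts trivially on $\mathcal L_\delta|_x$. By Proposition 8, $(\delta,0)\in\Sigma_w$. ∎

## 8. Linear equations for every spherical subalgebra

Finally we remove the minimal rank hypothesis from the description by kernels in [FR]. For symmetric subalgebras the result is Kostant's [Ko], and the use of characteristic polynomials is his idea. Here the subalgebra need not be reductive.

Let $\mathfrak h\subset\mathfrak g$ be a subalgebra, and let $\mathfrak b'$ be a Borel subalgebra with $\mathfrak h+\mathfrak b'=\mathfrak g$. Choose a Cartan subalgebra of $\mathfrak b'$ and negative simple root vectors $y_i$. Regard $\lambda$ as a character of $\mathfrak b'$. Let $v\in V_\lambda$ be a $\mathfrak b'$-highest weight vector, and put $n_i=\langle\lambda,\alpha_i^\vee\rangle$.

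Choose $z_i\in\mathfrak h\cap(y_i+\mathfrak b')$. It preserves the span of $v,y_iv,\dots,y_i^{n_i}v$. Let $c_i$ be its characteristic polynomial on this span.

**Proposition 9.** *For every $\mathfrak h$-module $E$, evaluation at $v$ identifies $\operatorname{Hom}_{\mathfrak h}(V_\lambda,E)$ with*
$$
\{a\in E:\ ya=\lambda(y)a\ \text{ for all }y\in\mathfrak h\cap\mathfrak b',\quad c_i(z_i)a=0\ \text{ for all }i\}.
$$

*Proof.* Let $\mathcal V$ be the Verma module of highest weight $\lambda$, with generator $\tilde v$. By the Poincaré–Birkhoff–Witt theorem,
$$
\mathcal V\cong U(\mathfrak h)\otimes_{U(\mathfrak h\cap\mathfrak b')}\mathbb C_\lambda
$$
as an $\mathfrak h$-module. The kernel of $\mathcal V\to V_\lambda$ is generated over $\mathfrak g$ by the $\mathfrak b'$-eigenvectors $y_i^{n_i+1}\tilde v$. Since $U(\mathfrak g)=U(\mathfrak h)U(\mathfrak b')$, these vectors also generate it over $\mathfrak h$.

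The algebra $\mathfrak b'$ preserves $\mathbb C[y_i]\tilde v$ and does not raise the degree in $y_i$. So $c_i(z_i)\tilde v-y_i^{n_i+1}\tilde v$ is a linear combination of $\tilde v,\dots,y_i^{n_i}\tilde v$. By the Cayley–Hamilton theorem its image in $V_\lambda$ is zero. The images of $\tilde v,\dots,y_i^{n_i}\tilde v$ are linearly independent, so $c_i(z_i)\tilde v=y_i^{n_i+1}\tilde v$. The stated relations therefore present $V_\lambda$ as an $\mathfrak h$-module. ∎

In the setting and notation of [FR], take $\mathfrak b'$ to be the Borel subalgebra of their point $\hat y_0$, and take $E=E_\nu^*$. By [FR, §2.3] one may choose $z_i=X_{-\rho(\hat y_0\alpha_i)}$. This element is nilpotent, so $c_i(t)=t^{n_i+1}$. For simple roots outside their set $\mathcal D$, the corresponding equation follows from the $(\mathfrak h\cap\mathfrak b')$-equations by $\mathfrak{sl}_2$-theory. This recovers their Theorem 1.

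For every connected reductive spherical subgroup, Proposition 9 thus gives the equations of the multiplicity space, and Theorem 1 gives the dimension of their solution space.
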